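\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\no}{\mathbf{n}}
\newcommand{\ta}{\mathbf{t}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\Evol}{E_{\mathrm{vol},r}}
\allowdisplaybreaks

\begin{document}

\title[A sharp interface limit through topology changes]
{The sharp interface limit of the planar Navier--Stokes/Allen--Cahn system through all topology changes: Global regularity and convergence rates}
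\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes/Allen--Cahn system with constant mobility in a bounded convex domain of the plane. Its sharp interface limit couples the Navier--Stokes equations with surface tension to curve shortening flow. Convergence rates have been known under the hypothesis that this limit stays regular and away from the boundary. We remove the hypothesis and continue the estimates past the topology changes. First, we prove a Gage--Hamilton--Grayson theorem for the coupled system with regular data of any size: the curves remain embedded and disjoint, each shrinks to a round point at the time given by its initial area divided by $2\pi$, and the velocity gradient is H\"older continuous across these times. Second, we prove that the phase-field solutions converge to this unique global solution, together with their energies, at an algebraic rate which is uniform on the time interval $[0,\infty)$.
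\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
The main reason for replacing a fluid interface by a diffuse layer is that the resulting equations remain meaningful when the interface changes its topology. A full justification of a phase-field model should therefore identify its limit during and after such an event. For the scalar Allen--Cahn equation, the comparison principle makes this possible~\cite{ESS}. Once the interface drives a fluid, there is no comparison principle for the system, and it is not clear which singularities the limit can form.

We consider the Navier--Stokes/Allen--Cahn system with constant mobility (cf.~\cite{LiuShen}). In its sharp interface limit, the interface exerts a capillary force on the fluid, and its normal speed is the sum of the normal fluid velocity and the mean curvature. Strong solutions of this free boundary problem exist for short times~\cite{Maekawa,AbelsMoser}. The known convergence results are of two kinds.

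The first kind is quantitative and presupposes a regular limit. Abels and Liu~\cite{AbelsLiu}, for Stokes flow, and Abels and Fei~\cite{AbelsFei} used asymptotic expansions in the plane; three dimensions were recently reached by this method in~\cite{AFLM}. Hensel and Liu~\cite{HenselLiu} obtained optimal rates in two and three dimensions with the relative energy of Fischer, Laux and Simon~\cite{FLS}. Abels, Fischer and Moser~\cite{AFM} extended that approach to vanishing mobility. All these estimates end before the first singularity of the limit and before any contact with the boundary.

The second kind is global in time and uses varifolds. Liu, Sato and Tonegawa~\cite{LST} treated shear-thickening fluids. Very recently, Liu and Tonegawa~\cite{LiuTonegawa} identified the limit of the Newtonian system on the two-dimensional torus as a Brakke flow. The notion of Brakke flow allows for singularities and higher multiplicity, and it does not by itself provide uniqueness or a rate of convergence.

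In the present work we obtain a result which is both global and quantitative, for the model of~\cite{HenselLiu} in a convex planar domain. We determine all singularities of the limit system: for regular data of any size, the only event is the extinction of a curve in a round point. We then prove convergence with a rate through all these events. To our knowledge, this is the first quantitative sharp interface limit past a topology change for a phase-field model coupled to a fluid.

Without a fluid, the description of the singularities is the theorem of Gage and Hamilton~\cite{GageHamilton} and Grayson~\cite{Grayson}. Versions with a prescribed regular forcing are known, see for instance~\cite{Oaks}. They do not apply here, since the velocity is driven by the very curvature whose blow-up is in question, and the energy controls it only in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Our central observation is that
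\begin{equation}\label{eq:key}
\int^{T_*}\|\nabla v(\cdot,t)\|_{L^\infty(\Omega)}\,dt<\infty
\end{equation}
holds up to a first singular time $T_*$, whatever the nature of the singularity. In other words, the fluid can distort the interface only by a finite amount.

Several known ideas enter the proof. Length ratios are bounded with Huisken's monotonicity formula~\cite{Huisken90}, as is customary for flows with transport~\cite{LST,TakasaoTonegawa}. For~\eqref{eq:key} we adapt a device of Foias, Guillop\'e and Temam~\cite{FGT} from the three-dimensional Navier--Stokes equations. We then show that the chord-arc comparison of Andrews and Bryan~\cite{AndrewsBryan}, which refines~\cite{Huisken98}, survives a drift satisfying~\eqref{eq:key}. The convergence proof uses a version of the relative energy inequality of~\cite{FLS,HenselLiu} with explicit dependence on a length scale. For mean curvature flow without a fluid, stability past a circular extinction was obtained by Fischer, Hensel, Marveggio and Moser~\cite{FHMM} through dynamic shifts in space and time. We use a simpler argument, at the price of a rate which we do not expect to be optimal.

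\subsection{The phase-field model and its sharp interface limit}
Throughout, $\Omega\subset\R^2$ is a bounded convex domain with smooth boundary. The potential $W\in C^2(\R)$ is nonnegative, vanishes exactly at $\pm1$, and satisfies $W''(\pm1)>0$. The phase-field model is
\begin{subequations}\label{eq:NSAC}
\begin{align}
\partial_tv_\eps+(v_\eps\cdot\nabla)v_\eps&=\Delta v_\eps-\nabla p_\eps-\nabla\cdot(\eps\nabla\varphi_\eps\otimes\nabla\varphi_\eps),\qquad\nabla\cdot v_\eps=0,\label{eq:NSAC1}\\
\partial_t\varphi_\eps+(v_\eps\cdot\nabla)\varphi_\eps&=\Delta\varphi_\eps-\eps^{-2}W'(\varphi_\eps)\label{eq:NSAC2}
\end{align}
\end{subequations}
in $\Omega\times(0,\infty)$, with $(\varphi_\eps,v_\eps)=(-1,0)$ on $\partial\Omega$. We set
\[
c_0:=\int_{-1}^1\sqrt{2W},\qquad\psi_\eps:=\int_{-1}^{\varphi_\eps}\sqrt{2W},\qquad
\mu_\eps:=\frac\eps2|\nabla\varphi_\eps|^2+\frac1\eps W(\varphi_\eps).
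\]

In the limit model, the interface $\II(t)$ is a finite union of disjoint Jordan curves $\II_i(t)\subset\Omega$. Let $\no$ be a unit normal, and let $\kappa$ and $V$ be the corresponding curvature and normal speed. The equations are
\begin{subequations}\label{eq:limit}
\begin{align}
\partial_tv+(v\cdot\nabla)v&=\Delta v-\nabla p+c_0\kappa\no\,\HH\llcorner\II(t),\qquad\nabla\cdot v=0&&\text{in }\Omega,\label{eq:limit1}\\
V&=\kappa+v\cdot\no&&\text{on }\II(t),\label{eq:limit2}
\end{align}
\end{subequations}
with $v=0$ on $\partial\Omega$. The phase indicator $\chi(\cdot,t)$ equals one at points enclosed by an odd number of curves, and zero elsewhere. We write $\mathcal A_i(t)$ for the area enclosed by $\II_i(t)$. Convexity of $\Omega$ will keep the interface away from the boundary; even without a fluid, curve shortening flow can leave a nonconvex domain.

\section{Main results}

Our first result describes the limit system for all times. The solution concepts are made precise at the end of this section.

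\begin{theorem}[Global regularity of the limit system]\label{thm:regularity}
Let $\II_1(0),\dots,\II_N(0)$ be disjoint Jordan curves of class $C^4$ in $\Omega$, and let $v_0\in W^{2,4}(\Omega;\R^2)$ be solenoidal and vanish on $\partial\Omega$. Then \eqref{eq:limit} has a unique global strong solution with these data in the sense of Definition~\ref{def:strong}. It has the following properties.
\begin{itemize}
\item[i)] The curve $\II_i(t)$ exists and is embedded exactly for $0\le t<T_i=\mathcal A_i(0)/(2\pi)$.
\item[ii)] The distances of the curves from each other and from $\partial\Omega$ are bounded below by a positive constant.
\item[iii)] There are points $x_i\in\Omega$ such that $(\II_i(t)-x_i)/\sqrt{2(T_i-t)}$ converges in $C^3$ to the unit circle as $t\uparrow T_i$.
\item[iv)] The gradient $\nabla v$ is H\"older continuous on $\overline\Omega\times[0,T]$ for every $T<\infty$, and $\int_0^\infty\|\nabla v\|_{L^\infty(\Omega)}\,dt<\infty$.
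\end{itemize}
\end{theorem}

To compare the two models, let $d_\II$ be the signed distance to $\II(t)$, positive where $\chi=1$. For a small length $r>0$ we put
\begin{equation}\label{eq:xi}
\xi_r:=\Big(1-\frac{d_\II^2}{r^2}\Big)_+^3\nabla d_\II,\qquad
\vartheta_r:=-\max\Big\{-1,\min\Big\{\frac{d_\II}{r},1\Big\}\Big\},
\end{equation}
with $\xi_r=0$ and $\vartheta_r=1$ if $\II(t)$ is empty. Following~\cite{FLS,HenselLiu}, we define
\begin{equation}\label{eq:functionals}
E_r:=\int_\Omega\frac12|v_\eps-v|^2+\mu_\eps-\xi_r\cdot\nabla\psi_\eps\,dx,\qquad
\Evol:=\frac1r\int_\Omega|\psi_\eps-c_0\chi|\,|\vartheta_r|\,dx,
\end{equation}
and $\EE_r:=E_r+\Evol$. The error which we estimate is
\[
\Err_\eps(t):=\|v_\eps-v\|_{L^2(\Omega)}+\|\psi_\eps-c_0\chi\|_{L^1(\Omega)}
+\Big|\int_\Omega\mu_\eps\,dx-c_0\HH(\II(t))\Big|.
\]

\begin{theorem}[Error estimate through all topology changes]\label{thm:convergence}
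There is $\gamma\in(0,1)$, depending only on $c_0$, with the following property. Let $(\II,v)$ be the solution from Theorem~\ref{thm:regularity}, let $K$ be the number of distinct values among $T_1,\dots,T_N$, and fix a sufficiently small $r_0>0$. Then there is a constant $C$ such that, for all $\eps,\delta\in(0,1]$, every weak solution of~\eqref{eq:NSAC} with $\EE_{r_0}(0)\le\delta$ satisfies
\begin{equation}\label{eq:mainEstimate}
\sup_{t\ge0}\,\Err_\eps(t)\le C\delta^{\gamma^K/2}.
\end{equation}
For each $T<\min_iT_i$ one has in addition $\sup_{t\le T}\Err_\eps(t)\le C(T)\delta^{1/2}$.
\end{theorem}

Taking $v_{\eps,0}=v_0$ and the truncated optimal profile around $\II(0)$ gives $\EE_{r_0}(0)\le C\eps^2$, see~\cite{FLS}. We call data with this bound well-prepared.

\begin{corollary}[Unconditional convergence]\label{cor:convergence}
If $\Err_\eps(0)\to0$, then $\Err_\eps\to0$ uniformly on $[0,\infty)$, and $\mu_\eps(\cdot,t)\,dx$ converges weakly-$*$ to $c_0\HH\llcorner\II(t)$ for every $t\ge0$. For well-prepared data, $\sup_{t\ge0}\Err_\eps(t)=O(\eps^{\gamma^K})$.
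\end{corollary}

In particular, no subsequence is needed, and the limit interface has multiplicity one at all times.

Section~\ref{sec:lipschitz} proves~\eqref{eq:key}. Section~\ref{sec:geometry} turns it into control of the geometry, and Section~\ref{sec:extinction} deduces regularity up to an extinction time. The relative energy inequality is derived in Section~\ref{sec:relEnergy}, and the main results are proved in Section~\ref{sec:proofs}. The appendix contains the short-time existence result that we use.

We now state the two solution concepts. We abbreviate $\|\cdot\|_q=\|\cdot\|_{L^q(\Omega)}$, and a subscript $\sigma$ denotes the usual spaces of solenoidal fields.

\begin{definition}[Weak solutions of the phase-field model]\label{def:weak}
A weak solution of~\eqref{eq:NSAC} is a pair with $|\varphi_\eps|\le1$ and
\[
v_\eps\in L^\infty(0,T;L^2_\sigma)\cap L^2(0,T;H^1_0),\qquad
\varphi_\eps+1\in H^1(0,T;L^2)\cap L^2(0,T;H^2\cap H^1_0)
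\]
for all $T<\infty$, which satisfies \eqref{eq:NSAC1} against solenoidal test fields and \eqref{eq:NSAC2} almost everywhere.
\end{definition}

This is the regularity class of~\cite{HenselLiu}. Such solutions exist for finite-energy data with $|\varphi_{\eps,0}|\le1$ and $\varphi_{\eps,0}=-1$ on $\partial\Omega$, by the Galerkin scheme of~\cite{LinLiu} and the maximum principle. In the plane, $v_\eps$ and $\nabla\varphi_\eps$ lie in $L^4(\Omega\times(0,T))$, so that $\partial_tv_\eps\in L^2(0,T;(H^1_{0,\sigma})')$. Hence $(\varphi_\eps,v_\eps)$ is continuous in time with values in $H^1\times L^2$, and the usual chain rules for the energies hold.

Let $\mathbb P$ be the Helmholtz projection and $A=-\mathbb P\Delta$ the Stokes operator. For a compact interval $J$, put
\[
\mathbb E(J):=L^8(J;W^{2,4}\cap W^{1,4}_{0,\sigma})\cap W^{1,8}(J;L^4_\sigma).
\]
We call the values of functions in $\mathbb E(J)$ at a fixed time \emph{admissible velocities}; they include the fields $v_0$ of Theorem~\ref{thm:regularity}. By maximal regularity~\cite{GigaSohr}, the solution of $\partial_tv+Av=f\in L^8(J;L^4_\sigma)$ with an admissible initial value belongs to $\mathbb E(J)$. Interpolation and Sobolev embedding give
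\begin{equation}\label{eq:embedding}
\mathbb E(J)\hookrightarrow C^{1+\alpha',(1+\alpha')/2}(\overline\Omega\times J)\qquad\text{for all }\alpha'\in(0,\tfrac14).
\end{equation}
We fix $\alpha:=\frac15$ and write $\Sone=\R/2\pi\mathbb Z$.

\begin{definition}[Strong solutions of the limit model]\label{def:strong}
A \emph{strong solution} on a compact interval $J$ consists of $v\in\mathbb E(J)$ and a finite, possibly empty, family of maps
\begin{equation}\label{eq:classX}
X_i\in L^\infty(J;C^{3,\alpha}(\Sone;\R^2))\cap C^1(J;C^1(\Sone;\R^2)).
\end{equation}
The $X_i(\cdot,t)$ are required to be embeddings with disjoint images $\II_i(t)\subset\Omega$. Equation \eqref{eq:limit1} holds against solenoidal test fields, and \eqref{eq:limit2} holds pointwise. On a half-open interval, we require all this on compact subintervals.

In a \emph{global strong solution}, $v\in\mathbb E([0,T])$ for all $T<\infty$. Each $X_i$ is defined on an interval $[0,T_i)$ and satisfies \eqref{eq:classX} on compact subintervals, and the length of $\II_i(t)$ tends to zero as $t\uparrow T_i$ if $T_i<\infty$. The other conditions hold with $\II(t)=\bigcup_{T_i>t}\II_i(t)$.
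\end{definition}

\section{A Lipschitz estimate for the velocity}\label{sec:lipschitz}

In Sections~\ref{sec:lipschitz}--\ref{sec:extinction}, we fix a strong solution on an interval $[t_0,T_*)$ with $T_*<\infty$. Constants may depend on this solution but not on $t\in[t_0,T_*)$. We set
\[
\beta(t):=\|\nabla v(\cdot,t)\|_\infty,\qquad y_i(t):=\int_{\II_i(t)}\kappa^2\,ds,\qquad z_i(t):=\int_{\II_i(t)}\kappa_s^2\,ds,
\]
where $s$ is arclength, and $y:=\sum_iy_i$, $z:=\sum_iz_i$.

\subsection{Preliminaries}
We orient each curve counterclockwise, with unit tangent $\ta=(\cos\theta,\sin\theta)$ and inner normal $\no=\ta^\perp$, so that $\kappa=\theta_s$. Let $2\pi R_i$ be the length of $\II_i$. We drop the index $i$ when only one curve is involved.

Reparametrization by constant speed, $|X_u|=R$, preserves the class~\eqref{eq:classX}. Then \eqref{eq:limit2} reads
\begin{equation}\label{eq:X}
X_t=\kappa\no+v(X,t)+\omega X_u
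\end{equation}
with a scalar function $\omega$. After a time-dependent shift of $u$ we have $\int_{\Sone}\omega\,du=0$. We always use this \emph{normalized parametrization}. With $b_1:=\ta\cdot\partial_sv$ and $b_2:=\no\cdot\partial_sv$, differentiation of \eqref{eq:X} in $u$ gives
\begin{equation}\label{eq:angle}
\frac{R'}R=-\kappa^2+b_1+\omega_u,\qquad\theta_t=\kappa_s+b_2+\omega\theta_u.
\end{equation}
Since $y_i=R^{-1}\int\theta_u^2\,du$, we have $y_i'=-(R'/R)y_i-2R^{-1}\int\theta_{uu}\theta_t\,du$. Therefore
\begin{equation}\label{eq:curvatureEvolution}
2\pi R_i'=\int_{\II_i}b_1-\kappa^2\,ds,\qquad
y_i'=-2z_i+\int_{\II_i}\kappa^4-2\kappa_sb_2-\kappa^2b_1\,ds.
\end{equation}

From $\int_{\II_i}\kappa\,ds=2\pi$ we get $y_i\ge2\pi/R_i$. As $v$ is solenoidal, we also get $\mathcal A_i'=-2\pi$. Thus
\begin{equation}\label{eq:area}
\mathcal A_i(t)=2\pi(T_i-t),\qquad\text{where }T_i:=t_0+\frac{\mathcal A_i(t_0)}{2\pi}\ge T_*.
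\end{equation}
Testing \eqref{eq:limit1} with $v$ gives
\begin{equation}\label{eq:energy}
\frac d{dt}\Big(\frac12\|v\|_2^2+c_0\HH(\II)\Big)=-\|\nabla v\|_2^2-c_0y.
\end{equation}
So $\|v\|_2$ and the lengths are bounded, and $\|\nabla v\|_2^2+y\in L^1(t_0,T_*)$. By Ladyzhenskaya's inequality, $v\in L^4(\Omega\times(t_0,T_*))$.

Define the maximal length ratio
\[
D(t):=\sup_{x\in\R^2,\ r>0}\frac{\HH(\II(t)\cap B_r(x))}r.
\]
The inequality of Meyers and Ziemer~\cite{MeyersZiemer} states that, with an absolute constant,
\begin{equation}\label{eq:MZ}
\int_{\II(t)}|f|\,ds\le CD(t)\int_{\R^2}|\nabla f|\,dx
\end{equation}
for compactly supported Lipschitz functions $f$, and hence for rapidly decaying ones. We apply it to squares and use Sobolev's inequality or an extension operator. This yields
\begin{equation}\label{eq:trace}
\int_\II|f|^2\,ds\le CD\|\nabla f\|_{4/3}^2\quad\text{for }f\in W^{1,4/3}_0(\Omega),\qquad
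\int_\II|\nabla v|^2\,ds\le CD\|\nabla v\|_2\|Av\|_2.
\end{equation}

For $f\in L^4_\sigma$, let $\|f\|_{-1}$ be the supremum of $\int_\Omega f\cdot\eta\,dx$ over all $\eta\in C^\infty_{c,\sigma}(\Omega)$ with $\|\nabla\eta\|_{4/3}\le1$. The next lemma shows that, modulo gradients, the capillary force is a function.

\begin{lemma}\label{lem:force}
For any finite union $\II$ of disjoint $C^3$ Jordan curves in $\Omega$, there is $F=F[\II]\in L^4_\sigma$ such that $\int_\Omega F\cdot\eta\,dx=c_0\int_\II\kappa\no\cdot\eta\,ds$ for all $\eta\in W^{1,4/3}_{0,\sigma}$. Moreover,
\[
\|F\|_4\le C\sqrt{Dz},\qquad\|F\|_{-1}\le C\sqrt{Dy}.
\]
\end{lemma}

\begin{proof}
Write $\eta\in C^\infty_{c,\sigma}(\Omega)$ as $\nabla^\perp\Psi$ with $\Psi\in C_c^\infty(\Omega)$. Then $\no\cdot\eta=\partial_s\Psi$, and \eqref{eq:trace} gives
\[
\Big|\int_\II\kappa\no\cdot\eta\,ds\Big|=\Big|\int_\II\kappa_s\Psi\,ds\Big|\le C\sqrt{Dz}\,\|\eta\|_{4/3}.
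\]
Duality provides $F$ and the first bound. The second bound, and the extension to all $\eta\in W^{1,4/3}_{0,\sigma}$, follow from \eqref{eq:trace} applied to $\eta$.
\end{proof}

Consequently $\partial_tv+Av=F-\mathbb P(v\cdot\nabla)v$, and for $t_0\le t_1\le t<T_*$,
\begin{equation}\label{eq:duhamel}
v(t)=e^{-(t-t_1)A}v(t_1)+\int_{t_1}^te^{-(t-t')A}\big(F-\mathbb P(v\cdot\nabla)v\big)(t')\,dt'.
\end{equation}
For fixed $t_1$, the first term is bounded in $C^1(\overline\Omega)$ by \eqref{eq:embedding}. The Stokes semigroup is bounded and analytic on $L^q_\sigma$ for $1<q<\infty$, with $\|e^{-tA}f\|_{W^{2,q}}\le Ct^{-1}\|f\|_q$, see~\cite{Giga}. The case $q=\frac43$ gives, by interpolation and duality, $\|e^{-tA}f\|_4\le Ct^{-1/2}\|f\|_{-1}$. The case $q=4$ and the Gagliardo--Nirenberg inequalities then give
\begin{equation}\label{eq:semigroup}
\|e^{-tA}f\|_\infty\le Ct^{-\frac34}\|f\|_{-1},\qquad
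\|\nabla e^{-tA}f\|_\infty\le C\min\big\{t^{-\frac34}\|f\|_4,\,t^{-\frac54}\|f\|_{-1}\big\}.
\end{equation}
Splitting the time integral where the last two bounds agree, we find
\begin{equation}\label{eq:semigroupIntegrated}
\int_0^\infty\|\nabla e^{-tA}f\|_\infty\,dt\le C\|f\|_4^{1/2}\|f\|_{-1}^{1/2}\le C\|f\|_4.
\end{equation}

\subsection{Bound on the length ratios}
We use Huisken's formula with a kernel whose center moves with the averaged flow. The error term then involves only $\nabla v$.

\begin{lemma}\label{lem:density}
The function $D$ is bounded on $[t_0,T_*)$.
\end{lemma}

\begin{proof}
Extend $v$ by zero to $\R^2$. Fix $t_1\in(t_0,T_*)$, $x_1\in\R^2$ and $r>0$. For $t\le t_1$, put $\ell(t):=(r^2+t_1-t)^{1/2}$ and
\[
G(x,t):=\frac1\ell\exp\Big(-\frac{|x-\bar x(t)|^2}{4\ell^2}\Big),\qquad
\bar x'=\bar v:=\frac{\int_{\R^2}vG\,dx}{\int_{\R^2}G\,dx},\qquad\bar x(t_1)=x_1.
\]
The equation for $\bar x$ has a right hand side which is Lipschitz in $\bar x$. The kernel satisfies
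\[
\partial_tG+\bar v\cdot\nabla G+\ta\cdot(\nabla^2G)\ta+\frac{(\partial_\no G)^2}G=0.
\]
Integration by parts along the curves gives $\int_\II\ta\cdot(\nabla^2G)\ta\,ds=-\int_\II\kappa\,\partial_\no G\,ds$ and $\int_\II\bar v\cdot\nabla G\,ds=\int_\II(\bar v\cdot\no)(\partial_\no G-\kappa G)\,ds$. With $\tilde\kappa:=\kappa-\partial_\no G/G$ we obtain
\begin{align*}
\frac d{dt}\int_\II G\,ds&=\int_\II\partial_tG+V(\partial_\no G-\kappa G)\,ds\\
&=-\int_\II\big(\tilde\kappa^2+\tilde\kappa\,(v-\bar v)\cdot\no\big)G\,ds\le\frac14\int_\II|v-\bar v|^2G\,ds.
\end{align*}
Since $\bar v$ is the Gaussian mean of $v$, the weighted Gaussian Poincar\'e inequality reads
\[
\int_{\R^2}\Big(1+\frac{|x-\bar x|^2}{\ell^2}\Big)|v-\bar v|^2G\,dx\le C\ell^2\int_{\R^2}|\nabla v|^2G\,dx.
\]
Together with \eqref{eq:MZ} and $\ell G\le1$, it gives
\begin{align*}
\int_\II|v-\bar v|^2G\,ds&\le CD\int_{\R^2}\Big(|v-\bar v||\nabla v|+\frac{|x-\bar x|}{\ell^2}|v-\bar v|^2\Big)G\,dx\\
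&\le CD\,\ell\int_{\R^2}|\nabla v|^2G\,dx\le CD\|\nabla v\|_2^2.
\end{align*}
At time $t_0$ we have $\int_\II G\,ds\le CD(t_0)$, and at time $t_1$ we have $G\ge e^{-1/4}/r$ on $B_r(x_1)$. Taking the supremum over $x_1$ and $r$, we find
\[
D(t_1)\le CD(t_0)+C\int_{t_0}^{t_1}D\,\|\nabla v\|_2^2\,dt.
\]
As $D$ is bounded on compact subintervals, Gronwall's lemma and \eqref{eq:energy} conclude the proof.
\end{proof}

From now on, $D$ is absorbed into the constants.

\subsection{Integrability of the Lipschitz norm}

\begin{proposition}\label{prop:lipschitz}
We have $\beta\in L^1(t_0,T_*)$.
\end{proposition}

\begin{proof}
We proceed in three steps.

\textit{Step 1: Evolution of the dissipation.}
By \eqref{eq:curvatureEvolution} and Young's inequality,
\begin{equation}\label{eq:yi}
y_i'+\frac32z_i\le2\int_{\II_i}\kappa^4\,ds+C\int_{\II_i}|\nabla v|^2\,ds.
\end{equation}
We test the equation for $v$ with $Av$. Lemma~\ref{lem:force} and the bound $\|(v\cdot\nabla)v\|_2\le C\|v\|_2^{1/2}\|\nabla v\|_2\|Av\|_2^{1/2}$ lead to
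\begin{equation}\label{eq:H1}
\frac d{dt}\|\nabla v\|_2^2+\frac32\|Av\|_2^2\le C_1z+C\|\nabla v\|_2^4.
\end{equation}
Let $\Lambda:=1+C_1$ and $Y:=1+\|\nabla v\|_2^2+\Lambda y$. Then $Y\in L^1(t_0,T_*)$ by \eqref{eq:energy}. Adding the two inequalities and using \eqref{eq:trace}, we get
\begin{equation}\label{eq:Y}
Y'+z+\|Av\|_2^2\le2\Lambda\int_\II\kappa^4\,ds+CY^2.
\end{equation}

\textit{Step 2: A higher-order bound which survives blow-up.}
On $\II_i$ we have $\max\kappa^2\le y_i/(2\pi R_i)+2\sqrt{y_iz_i}\le y_i^2+2\sqrt{y_iz_i}$. Hence $\int_\II\kappa^4\,ds\le y^3+2y^{3/2}z^{1/2}$, and \eqref{eq:Y} gives $Y'+\frac12z\le CY^3$. As in~\cite{FGT}, we divide by $Y^2$ and integrate:
\[
\frac12\int_{t_0}^t\frac z{Y^2}\,dt'\le\frac1{Y(t)}+C\int_{t_0}^tY\,dt'\le C.
\]
H\"older's inequality now yields
\begin{equation}\label{eq:FGT}
\int_{t_0}^{T_*}(yz)^{1/4}\,dt\le\Big(\int_{t_0}^{T_*}\frac z{Y^2}\,dt\Big)^{1/4}\Big(\int_{t_0}^{T_*}Y\,dt\Big)^{3/4}<\infty.
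\end{equation}

\textit{Step 3: Estimates for the velocity.}
Let $m(t):=\|v(t)\|_\infty$. Since $\|\mathbb P(v\cdot\nabla)v\|_{-1}\le m\|v\|_4$, Lemma~\ref{lem:force}, \eqref{eq:duhamel} and \eqref{eq:semigroup} give
\[
m(t)\le C(t_1)+C\int_{t_1}^t(t-t')^{-3/4}\big(\sqrt y+m\|v\|_4\big)(t')\,dt'.
\]
By the Hardy--Littlewood--Sobolev inequality, convolution with $t^{-3/4}$ maps $L^2$ to $L^4$. Therefore
\[
\|m\|_{L^4(t_1,t)}\le C(t_1)+C\|v\|_{L^4(\Omega\times(t_1,T_*))}\|m\|_{L^4(t_1,t)}.
\]
For $t_1$ close to $T_*$ the last term can be absorbed, so $m\in L^4(t_0,T_*)$.

Next we take the gradient in \eqref{eq:duhamel} and integrate in time. We use Fubini's theorem, \eqref{eq:semigroupIntegrated}, Lemma~\ref{lem:force}, and $\|(v\cdot\nabla)v\|_4\le m\|\nabla v\|_2^{1/2}\beta^{1/2}$. This gives
\[
\int_{t_0}^t\beta\,dt'\le C+C\int_{t_0}^t(yz)^{1/4}+m\|\nabla v\|_2^{1/2}\beta^{1/2}\,dt'\le C+C\Big(\int_{t_0}^t\beta\,dt'\Big)^{1/2}.
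\]
The last step uses \eqref{eq:FGT} and H\"older's inequality with exponents $4,4,2$. The claim follows.
\end{proof}

\section{Control of the geometry}\label{sec:geometry}

\begin{lemma}[No collisions]\label{lem:avoidance}
The distances $\dist(\II_i(t),\II_j(t))$, $i\ne j$, and $\dist(\II_i(t),\partial\Omega)$ are bounded below on $[t_0,T_*)$ by a positive constant.
\end{lemma}

\begin{proof}
Let $x\in\II_i$ and $x'\in\II_j$ realize the distance $d$ of the two curves, and put $\ee=(x'-x)/d$. The tangents at both points are orthogonal to $\ee$. Moving both points in the same direction, the second-order condition gives $\ee\cdot(\kappa\no(x')-\kappa\no(x))\ge0$. By \eqref{eq:X}, $d'\ge-\beta d$ for almost every $t$.

Next, let $\{x\cdot\ee<c\}$ with $|\ee|=1$ be a half-plane containing $\Omega$, and let $d=\min_{\II_i}(c-x\cdot\ee)$. At a minimum point, $\kappa\no\cdot\ee\le0$ and $|v|\le\beta\dist(x,\partial\Omega)\le\beta d$. Again $d'\ge-\beta d$. By convexity, $\dist(\II_i,\partial\Omega)$ is the infimum of these quantities $d$. Both claims follow from Proposition~\ref{prop:lipschitz}.
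\end{proof}

For a single curve we use the comparison function of Andrews and Bryan~\cite{AndrewsBryan},
\[
f(l,a):=\frac2a\arctan\Big(a\sin\frac l2\Big),\qquad l\in[0,2\pi],\quad a>0.
\]
It is symmetric about $l=\pi$, strictly concave in $l$, and nonincreasing in $a$. Moreover, $f\le\min\{l,\pi/a\}$ and $f_l(0,a)=1$. With $Q=1+a^2\sin^2\frac l2$ one has $f_l=Q^{-1}\cos\frac l2$, and a direct computation gives
\begin{equation}\label{eq:ABidentity}
4f_{ll}+f+\frac{4f_l(\cos\frac l2-f_l)}{\sin\frac l2}=f-\frac{2\sin\frac l2}Q=-af_a.
\end{equation}
The only nonlinear term on the left has a favorable sign when $f$ is multiplied by a factor less than one. This allows us to pay for the drift with such a factor.

\begin{proposition}[Chord-arc comparison with drift]\label{prop:AB}
Let $t_1\in[t_0,T_*)$, $\lambda_1\in(0,1]$ and $a_1>0$. For one of the curves, put
\[
\lambda(t):=\lambda_1\exp\Big(-2\int_{t_1}^t\beta\,dt'\Big),\qquad a(t):=a_1\exp\Big(-\int_{t_1}^tR^{-2}\,dt'\Big).
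\]
If the inequality
\begin{equation}\label{eq:AB}
|X(u+l,t)-X(u,t)|\ge\lambda(t)R(t)f(l,a(t))\qquad\text{for all }u\in\Sone,\ l\in[0,2\pi]
\end{equation}
holds at $t=t_1$, then it holds for all $t\in[t_1,T_*)$.
\end{proposition}

\begin{proof}
We replace $\lambda$ by $(1-\nu)e^{-\nu(t-t_1)}\lambda$ with $\nu\in(0,1)$, and let $\nu\downarrow0$ at the end. Put
\[
g:=\lambda f(l,a),\qquad d:=|X(u+l)-X(u)|,\qquad Z:=d-Rg.
\]
Then $Z>0$ for $0<l<2\pi$ at time $t_1$. Since $\lambda\le1-\nu$, we also have $Z>0$ for $l\in(0,2\pi)$ near the endpoints, locally uniformly in time. If the claim fails, there is thus a first time $t>t_1$ at which $Z$ vanishes at some $(u,l)$ with $0<l<2\pi$. By symmetry we may assume $l\le\pi$. At this point $Z$ has a spatial minimum, and $\partial_tZ\le0$.

\textit{Step 1: The configuration at the minimum.}
Indices $1$ and $2$ refer to the parameters $u$ and $u+l$. Let $\ee:=(X_2-X_1)/d$. The first-order conditions are
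\[
\ee\cdot\ta_1=\ee\cdot\ta_2=g_l=\cos\phi\qquad\text{for some }\phi\in(0,\tfrac\pi2].
\]
Suppose that $\ta_1=\ta_2$. Then $\ee\cdot\no_1=\ee\cdot\no_2\ne0$, so the open chord lies inside the curve near one endpoint and outside near the other. It therefore meets the curve at a third point. Let $l',l''\in(0,\pi]$ be the distances in $\Sone$ from the parameter of this point to $u$ and $u+l$. Then $l\le l'+l''$. As $g$ is increasing and strictly concave on $[0,\pi]$, we get $d\ge Rg(l')+Rg(l'')>Rg(l)$, which is a contradiction.

Hence $\ta_1$ and $\ta_2$ are mirror images with respect to $\ee$. Their sum is parallel to $\ee$, and they enclose the angle $2\phi$. Moving the two points apart along the curve with equal speed, the second-order condition yields the first of the inequalities
\begin{equation}\label{eq:secondOrder}
\ee\cdot(\kappa_2\no_2-\kappa_1\no_1)\ge\frac{4g_{ll}}R,\qquad\int_{X([u,u+l])}\kappa^2\,ds\ge\frac{4\phi^2}{Rl}.
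\end{equation}
The second one is the Cauchy--Schwarz inequality.

\textit{Step 2: The time derivative.}
From \eqref{eq:X} and \eqref{eq:angle},
\begin{align*}
\partial_td&=\ee\cdot(\kappa_2\no_2-\kappa_1\no_1)+\ee\cdot(v_2-v_1)+g_lR(\omega_2-\omega_1),\\
R(\omega_2-\omega_1)&=lR'+\int_{X([u,u+l])}\kappa^2-b_1\,ds.
\end{align*}
We have $|v_2-v_1|\le\beta d=\beta Rg$ and $|b_1|\le\beta$. Also $R'\le-1/R+\beta R$ by \eqref{eq:curvatureEvolution}, while $g_l\ge0$ and $g-lg_l\ge0$. With \eqref{eq:secondOrder} we obtain
\[
\partial_tZ\ge\frac1R\Big(4g_{ll}+g-lg_l+\frac{4g_l\phi^2}l\Big)-2\beta Rg-R\,\partial_tg.
\]
The function $\arccos^2$ is convex on $[0,1]$. Its tangent line at $\cos\frac l2$ gives
\[
\phi^2\ge\frac{l^2}4+\frac l{\sin\frac l2}\Big(\cos\frac l2-g_l\Big).
\]
Since $0\le g_l=\lambda f_l\le f_l$, the bracket is therefore at least $\lambda$ times the left hand side of \eqref{eq:ABidentity}, that is, at least $-\lambda af_a$. On the other hand, $\partial_tg=-(2\beta+\nu)g-R^{-2}\lambda af_a$. Thus $\partial_tZ\ge\nu Rg>0$, a contradiction.
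\end{proof}

\begin{corollary}\label{cor:geometry}
Each curve has the following properties on $[t_0,T_*)$.
\begin{itemize}
\item[i)] There is $c>0$ such that $|X(u+l)-X(u)|\ge cRl$ for $l\in[0,\pi]$.
\item[ii)] $2(T_i-t)\le R_i^2\le C(T_i-t)$.
\item[iii)] If $T_i=T_*$, then $\liminf_{t\uparrow T_*}\min_u|X(u+\pi)-X(u)|/R\ge2$.
\item[iv)] For every $\eta>0$ there is $C_\eta$ such that $\int_{\II_i}\kappa^4\,ds\le\eta z_i+C_\eta R_i^{-3}$.
\end{itemize}
\end{corollary}

\begin{proof}
Only times near $T_*$ need attention. Let $\nu\in(0,\frac14)$. By Proposition~\ref{prop:lipschitz}, we can choose $t_1$ with $\exp(-2\int_{t_1}^{T_*}\beta\,dt)\ge1-\nu$. The curve is embedded at time $t_1$, and $f\le\min\{l,\pi/a\}$. So \eqref{eq:AB} holds at $t_1$ with $\lambda_1=1-\nu$ and some large $a_1$. Hence, on $[t_1,T_*)$,
\begin{equation}\label{eq:ABconsequence}
|X(u+l)-X(u)|\ge(1-2\nu)Rf(l,a(t))\ge(1-2\nu)Rf(l,a_1).
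\end{equation}
This proves i).

The lower bound in ii) is the isoperimetric inequality combined with \eqref{eq:area}. For the upper bound, divide the curve into four arcs of equal length. By i), opposite arcs have distance at least $c\pi R/2$. By Besicovitch's inequality, the area of a Jordan quadrilateral is at least the product of the two distances between opposite sides. So $\mathcal A_i\ge(c\pi R/2)^2$.

If $T_i=T_*$, then ii) implies $a(t)\to0$, and thus $f(\pi,a(t))\to2$. As $\nu$ is arbitrary, \eqref{eq:ABconsequence} gives iii).

Property iv) is an interpolation inequality with a small $BMO$ factor, cf.~\cite{Strzelecki}; we include a proof. By \eqref{eq:ABconsequence}, there is $l_\nu>0$ such that every arc $I$ of length $\ell\le l_\nu R$ has a chord of length at least $(1-3\nu)\ell$. The mean $\ta_I$ of the tangent over $I$ then satisfies
\[
\frac1\ell\int_I|\ta-\ta_I|^2\,ds=1-|\ta_I|^2\le6\nu.
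\]
Center $I$ at a given point $s$. Take a bump function $\zeta\ge0$ on $I$ with $\int\zeta\,ds=1$ and $|\zeta_s|\le C\ell^{-2}$. If $\mathcal M$ is the Hardy--Littlewood maximal function of $|\ta_{ss}|$ along the curve, then
\[
|\kappa(s)|\le\Big|\int_I\zeta_s(\ta-\ta_I)\,ds\Big|+\int_I|\ta_{ss}|\,ds\le\frac{C\sqrt\nu}\ell+\ell\mathcal M(s).
\]
The choice $\ell=\min\{l_\nu R,\nu^{1/4}\mathcal M(s)^{-1/2}\}$ gives $\kappa^4\le C\nu\mathcal M^2+C(l_\nu R)^{-4}$. Since $|\ta_{ss}|^2=\kappa_s^2+\kappa^4$, the maximal inequality yields
\[
\int_{\II_i}\kappa^4\,ds\le C\nu\Big(z_i+\int_{\II_i}\kappa^4\,ds\Big)+Cl_\nu^{-4}R^{-3}
\]
with an absolute constant $C$. Taking $\nu$ small proves iv).
\end{proof}

\section{Regularity up to the extinction time}\label{sec:extinction}

We call the curve $\II_i$ \emph{vanishing} if $T_i=T_*$ and \emph{surviving} if $T_i>T_*$.

\begin{proposition}\label{prop:extinction}
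We have $v\in\mathbb E([t_0,T_*])$ and $z\in L^4(t_0,T_*)$. The surviving curves extend to $[t_0,T_*]$ in the class \eqref{eq:classX}, as disjoint embedded curves in $\Omega$. Each vanishing curve shrinks to a round point in the sense of Theorem~\ref{thm:regularity}~iii).
\end{proposition}

\begin{proof}
Let $\Pi$ be the projection onto functions of mean zero on $\Sone$. For each curve, define the periodic function $w:=\Pi(\theta-u)$ and the radius $\varrho:=\sqrt{2(T_i-t)}$. By Corollary~\ref{cor:geometry}, $\varrho\le R\le C\varrho$. We have $\kappa=(1+w_u)/R$ and
\begin{equation}\label{eq:q}
q_i:=y_i-\frac{2\pi}R=\frac1R\int_{\Sone}w_u^2\,du,\qquad z_i=\frac1{R^3}\int_{\Sone}w_{uu}^2\,du.
\end{equation}
The proof has five steps.

\textit{Step 1: Vanishing curves become round.}
By \eqref{eq:Y} and Corollary~\ref{cor:geometry}~iv), $Y'\le CY^2+C(T_*-t)^{-3/2}$. Since $Y$ is integrable, Gronwall's lemma gives $Y\le C(T_*-t)^{-1/2}$.

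Consider a vanishing curve, and let $\bar X(t)$ be the mean of $X(\cdot,t)$. Then $Ry_i\le C$, so the unit speed curves $(X-\bar X)/R$ are bounded in $H^2(\Sone)$ and precompact in $C^1$. Identify $\R^2$ with $\mathbb C$, and let $\sum_{k\neq0}\hat X_ke^{\mathrm iku}$ be a limit along a sequence $t\uparrow T_*$. Unit speed and Corollary~\ref{cor:geometry}~iii) imply
\[
\sum_kk^2|\hat X_k|^2=1\le\sum_{k\text{ odd}}|\hat X_k|^2.
\]
Only the modes $k=\pm1$ can therefore occur. Unit speed forces one of them to vanish, and the orientation shows that $\hat X_{-1}=0$. Every limit is thus a unit circle. With \eqref{eq:area} we conclude that
\begin{equation}\label{eq:round}
\|w\|_{L^\infty(\Sone)}\to0,\qquad R/\varrho\to1\qquad\text{as }t\uparrow T_*.
\end{equation}

\textit{Step 2: A coercive estimate for vanishing curves.}
Since the curve is closed, $\int e^{\mathrm i(u+w)}du=0$, and so $|\int e^{\mathrm iu}w\,du|\le\frac12\int w^2\,du$. By \eqref{eq:round}, the Fourier modes $\pm1$ of $w$ are $o(\|w\|_{L^2})$. Also $\int w_u^4\,du\le9\|w\|_{L^\infty}^2\int w_{uu}^2\,du$ by integration by parts. Hence
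\begin{equation}\label{eq:poincare}
\int w_u^2\,du\le\Big(\frac14+o(1)\Big)\int w_{uu}^2\,du,\qquad\int|w_u|^3+w_u^4\,du\le o(1)\int w_{uu}^2\,du.
\end{equation}
By \eqref{eq:curvatureEvolution},
\[
q_i'=-2z_i+\int_{\II_i}\kappa^2(\kappa^2-R^{-2})-2\kappa_sb_2-(\kappa^2-R^{-2})b_1\,ds.
\]
Here $R^4\kappa^2(\kappa^2-R^{-2})=2w_u+5w_u^2+4w_u^3+w_u^4$. By \eqref{eq:poincare}, the first term of the integral contributes at most $(\frac54+o(1))z_i$, and $\int_{\II_i}(\kappa^2-R^{-2})^2ds\le Cz_i$. For $t$ near $T_*$, Young's inequality and \eqref{eq:q}--\eqref{eq:poincare} give
\begin{equation}\label{eq:qEstimate}
q_i'+\frac23z_i\le C\int_{\II_i}|\nabla v|^2\,ds,\qquad\frac23z_i\ge\frac52\,\frac{q_i}{\varrho^2}.
\end{equation}

\textit{Step 3: The renormalized dissipation is bounded.}
For a surviving curve, \eqref{eq:yi} and Corollary~\ref{cor:geometry}~iv) give $y_i'+z_i\le C+C\int_{\II_i}|\nabla v|^2ds$. Set
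\[
\widetilde Y:=1+\|\nabla v\|_2^2+2\Lambda\Big(\sum_{\text{vanishing}}q_i+\sum_{\text{surviving}}y_i\Big)\le2Y.
\]
By \eqref{eq:H1}, \eqref{eq:qEstimate} and \eqref{eq:trace}, we have $\widetilde Y'+z+\|Av\|_2^2\le C\widetilde Y^2$ near $T_*$. As $\widetilde Y$ is integrable, Gronwall's lemma shows that
\begin{equation}\label{eq:renormalized}
\sup_{[t_0,T_*)}\widetilde Y+\int_{t_0}^{T_*}z+\|Av\|_2^2\,dt<\infty.
\end{equation}
In particular $\|v\|_8\le C$, and so $\|(v\cdot\nabla)v\|_4\le C\min\{\|Av\|_2,\beta\}$. From \eqref{eq:duhamel}, \eqref{eq:semigroup} and Lemma~\ref{lem:force} we get
\begin{equation}\label{eq:betaBootstrap}
\beta(t)\le C+C\int_{t_0}^t(t-t')^{-3/4}\big(\sqrt z+\min\{\|Av\|_2,\beta\}\big)(t')\,dt'.
\end{equation}
By \eqref{eq:renormalized} and the Hardy--Littlewood--Sobolev inequality, $\beta\in L^4(t_0,T_*)$.

For a vanishing curve, put $\tilde q:=q_i/\varrho^2$. Since $(\varrho^2)'=-2$, \eqref{eq:qEstimate} gives
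\[
\tilde q'\le-\frac{\tilde q}{2\varrho^2}+\frac{C\beta^2}\varrho,\qquad\text{and hence}\qquad(\tilde q^2)'\le C\beta^4
\]
near $T_*$. So $\tilde q$ is bounded. By \eqref{eq:q}, this means
\begin{equation}\label{eq:wDecay}
\|w_u\|_{L^2(\Sone)}\le CR^{3/2}.
\end{equation}
For surviving curves, \eqref{eq:wDecay} follows from \eqref{eq:renormalized}. Thus it holds for every curve.

\textit{Step 4: Regularity of the velocity.}
For each curve we introduce the time $\tau=\int_{t_0}^tR^{-2}dt'$. Then \eqref{eq:angle} becomes
\begin{equation}\label{eq:w}
\begin{aligned}
w_\tau-w_{uu}&=\mathcal N:=\Pi\big(R^2b_2+R^2\omega(1+w_u)\big),\\
R^2\omega_u&=\Pi\big(2w_u+w_u^2-R^2b_1\big).
\end{aligned}
\end{equation}
Since $\omega$ has mean zero, \eqref{eq:wDecay} implies
\begin{equation}\label{eq:omega}
\|R^2\omega\|_{L^\infty(\Sone)}+\|\mathcal N\|_{L^2(\Sone)}\le CR^{3/2}(1+\beta).
\end{equation}

We claim that $\beta\in L^p(t_0,T_*)$ implies $\sqrt z\in L^p(t_0,T_*)$ for $p\in\{4,8\}$. Let $\tilde w:=\varrho^{2/p-3/2}w$. Since $|\varrho_\tau|=R^2/\varrho\le C\varrho$, we have
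\[
\|\tilde w_\tau-\tilde w_{uu}\|_{L^2(\Sone)}\le CR^{2/p}(1+\beta).
\]
On functions of mean zero, the heat equation on $\Sone$ has maximal $L^p(L^2)$-regularity on bounded and unbounded time intervals. Using \eqref{eq:q} and $dt=R^2d\tau$, we obtain
\[
\int_{t_0}^{T_*}z_i^{p/2}\,dt\le C\int\|\tilde w_{uu}\|_{L^2(\Sone)}^p\,d\tau\le C+C\int_{t_0}^{T_*}(1+\beta)^p\,dt,
\]
which is the claim.

The case $p=4$ gives $\sqrt z\in L^4$. Since $t^{-3/4}$ is locally in $L^{8/7}$, \eqref{eq:betaBootstrap} then gives $\beta\in L^8$. The case $p=8$ gives $\sqrt z\in L^8$. Hence $F-\mathbb P(v\cdot\nabla)v\in L^8(t_0,T_*;L^4_\sigma)$, and $v\in\mathbb E([t_0,T_*])$ by maximal regularity.

\textit{Step 5: Regularity of the curves.}
Fix $\alpha'\in(\alpha,\frac14)$. By \eqref{eq:embedding}, $\nabla v$ is bounded in $C^{\alpha'}(\overline\Omega)$. On functions of mean zero, the norms of the heat semigroup from $L^2$ to $C^{1,\alpha'}$ and from $C^{\alpha'}$ to $C^{2,\alpha}$ are integrable over $(0,\infty)$. Thus \eqref{eq:w} and \eqref{eq:omega} show that $w$ is bounded in $C^{1,\alpha'}$. Then $\mathcal N$ is bounded in $C^{\alpha'}$, and so $w$ is bounded in $C^{2,\alpha}$.

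A surviving curve is therefore bounded in $C^{3,\alpha}$, with bounded $X_t$. It extends to a map in $C([t_0,T_*];C^3)$, and \eqref{eq:X}, \eqref{eq:angle} show that $X_t\in C([t_0,T_*];C^1)$. At time $T_*$ the surviving curves are embedded, disjoint and contained in $\Omega$, by Corollary~\ref{cor:geometry}~i) and Lemma~\ref{lem:avoidance}.

For a vanishing curve, interpolation with \eqref{eq:round} gives $w\to0$ in $C^2$. Averaging \eqref{eq:X} over $\Sone$, and using $\int\kappa\no\,ds=0$ and \eqref{eq:omega}, we get $|\bar X'|\le C$. So $\bar X(t)=x_i+O(T_*-t)$ for some point $x_i$, which lies in $\Omega$ by Lemma~\ref{lem:avoidance}. Together with $R/\varrho\to1$, this proves that $(X-x_i)/\varrho$ converges in $C^3$ to the unit circle, up to shifts of the parameter.
\end{proof}

\section{The relative energy at a given length scale}\label{sec:relEnergy}

\subsection{Admissible scales and coercivity}
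In this section, $J$ is a compact interval and $v\in\mathbb E(J)$. The interface $\II$ consists of disjoint Jordan curves of class \eqref{eq:classX} which move by \eqref{eq:limit2}. We allow for an additional force $F_*\in L^2(\Omega\times J)$, that is,
\begin{equation}\label{eq:forced}
\partial_tv+Av+\mathbb P(v\cdot\nabla)v=F[\II]+F_*.
\end{equation}
We now orient $\II$ by $\no=\nabla d_\II$; the vector $\kappa\no$ is unaffected.

\begin{definition}\label{def:scale}
A number $r\in(0,1]$ is an \emph{admissible scale} on $J$ if the following holds for all $t\in J$. The map $(x,\rho)\mapsto x+\rho\no(x)$ is injective on $\II(t)\times[-2r,2r]$ with values in $\Omega$, and
\[
|\kappa|\le\frac1{4r},\qquad|\kappa_s|\le\frac1{r^2},\qquad\|\nabla v\|_\infty\le\frac1{r^2}.
\]
\end{definition}

All sufficiently small scales are admissible. In this section, \emph{constants depend only on $c_0$}. Let $r$ be admissible, let $(\varphi_\eps,v_\eps)$ be a weak solution, and abbreviate
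\[
\xi=\xi_r,\quad\vartheta=\vartheta_r,\quad U=v_\eps-v,\quad\Phi=\psi_\eps-c_0\chi,\quad g_\eps=\sqrt{2W(\varphi_\eps)},\quad f_\eps=\eps\nabla\varphi_\eps-g_\eps\xi.
\]
Since $1-|\xi|^2\ge\vartheta^2$, the interfacial part of $E_r$ has the density
\begin{equation}\label{eq:density}
e_r:=\mu_\eps-\xi\cdot\nabla\psi_\eps=\frac{|f_\eps|^2+(1-|\xi|^2)g_\eps^2}{2\eps}\ge\frac{|f_\eps|^2+\vartheta^2g_\eps^2}{2\eps}.
\end{equation}
Since $0\le\psi_\eps\le c_0$, we also have $\Evol=r^{-1}\int_\Omega\Phi\vartheta\,dx$.

\begin{lemma}\label{lem:coercivity}
At each time, and for $0<r'\le r$,
\begin{align}
\int_{\{|d_\II|<r\}}|\Phi||U|\,dx&\le Cr\sqrt{\Evol}\,\big(r^{-1/2}\|U\|_2+r^{1/2}\|\nabla U\|_2\big),\label{eq:coercivity1}\\
\Err_\eps&\le C\EE_r+C\big(1+\HH(\II)\big)^{1/2}\EE_r^{1/2},\label{eq:coercivity2}\\
\tfrac12\EE_r\le\EE_{r'}&\le C(r/r')^2\EE_r.\label{eq:scales}
\end{align}
\end{lemma}

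\begin{proof}
We slice along normals as in~\cite{HenselLiu}. The Jacobian of the normal coordinates lies in $[\frac12,\frac32]$. For $x\in\II$, let $h(x)=\int_{-r}^r|\Phi(x+\rho\no)|\,d\rho$. As $|\Phi|\le c_0$, we have $h^2\le4c_0\int_{-r}^r|\rho||\Phi|\,d\rho$. Hence $\int_\II h^2\,ds\le Cr^2\Evol$. On each normal segment, $\sup|U|^2\le C\int_{-r}^r(r^{-1}|U|^2+r|\nabla U|^2)\,d\rho$. The Cauchy--Schwarz inequality gives \eqref{eq:coercivity1}.

The same bound on $h$ gives $\|\Phi\|_1\le r\Evol+Cr(\HH(\II)\Evol)^{1/2}$. Moreover,
\begin{equation}\label{eq:energyDifference}
\int_\Omega\mu_\eps\,dx-c_0\HH(\II)=\int_\Omega e_r-\Phi\,\nabla\cdot\xi\,dx,
\end{equation}
and $|\nabla\cdot\xi|\le C/r$. This proves \eqref{eq:coercivity2}.

For the volume terms, \eqref{eq:scales} is clear from \eqref{eq:xi}. Pointwise, $\xi_{r'}$ is a multiple of $\xi_r$ by a factor in $[0,1]$. So $e_r\le e_{r'}$ where $\xi_r\cdot\nabla\psi_\eps\ge0$, and $e_r\le2\mu_\eps\le2e_{r'}$ elsewhere. Conversely, $|\xi_r-\xi_{r'}|\le3(r/r')^2\vartheta_r^2$, and $\vartheta_r^2|\nabla\psi_\eps|\le\vartheta_r^2g_\eps(|f_\eps|+g_\eps)/\eps\le Ce_r$ by \eqref{eq:density}.
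\end{proof}

\subsection{Time evolution of the error functionals}
The next result is the stability estimate of~\cite{HenselLiu} in a scale-explicit form. We give the full proof, because the dependence on $r$ is essential.

\begin{proposition}\label{prop:relEnergy}
There is $C_*=C_*(c_0)$ such that, for every admissible scale $r$, the function $\EE_r$ is absolutely continuous on $J$ and
\[
\frac d{dt}\EE_r\le\frac{C_*}{r^2}\EE_r+\|F_*\|_2^2.
\]
If $\II$ is empty and $F_*=0$, then $\frac d{dt}E_r\le C_*\|\nabla v\|_\infty E_r$.
\end{proposition}

\begin{proof}
All integrals without a domain are taken over $\Omega$.

\textit{Step 1: The transport field.}
Let $P_\II$ be the nearest point projection onto $\II$. Fix $\zeta\in C_c^\infty(-2,2)$ with $\zeta=1$ on $[-1,1]$, and define
\[
B:=v+\zeta(d_\II/r)\big((v+\kappa\no)\circ P_\II-v\big).
\]
This field vanishes on $\partial\Omega$. On $\{|d_\II|<r\}$ it is constant along normals, and \eqref{eq:limit2} gives $\partial_td_\II+B\cdot\nabla d_\II=0$ there. Consequently, almost everywhere in $\Omega$,
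\begin{equation}\label{eq:transport}
(\xi\cdot\nabla)B=0,\qquad\partial_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi=0,\qquad\partial_t\vartheta+B\cdot\nabla\vartheta=0.
\end{equation}
In the tubular neighborhood, $\nabla^2d_\II=-\kappa(1-\kappa d_\II)^{-1}\ta\otimes\ta$. Definition~\ref{def:scale} thus gives
\begin{equation}\label{eq:bounds}
\begin{gathered}
|B-v|+|\nabla\xi|+|\nabla\vartheta|\le\frac Cr,\qquad|\nabla B|+|\nabla^2\xi|\le\frac C{r^2},\\
|\nabla\cdot\xi+(B-v)\cdot\xi|\le\frac{C|\vartheta|}r.
\end{gathered}
\end{equation}
The last bound follows from the others, because the expression vanishes on $\II$.

\textit{Step 2: Evolution of $E_r$.}
Put $H_\eps:=-\eps\Delta\varphi_\eps+W'(\varphi_\eps)/\eps$ and $\mathbf T_\eps:=\mu_\eps\mathrm{Id}-\eps\nabla\varphi_\eps\otimes\nabla\varphi_\eps$. Then $\nabla\cdot\mathbf T_\eps=H_\eps\nabla\varphi_\eps$ and $\partial_t\varphi_\eps+v_\eps\cdot\nabla\varphi_\eps=-H_\eps/\eps$. Since $\kappa=-\nabla\cdot\xi$ on $\II$ and $U$ is solenoidal, $\int F[\II]\cdot U=c_0\int\chi\,U\cdot\nabla(\nabla\cdot\xi)$. The regularity noted after Definition~\ref{def:weak} justifies the identities
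\begin{align*}
\frac d{dt}\frac12\|U\|_2^2&=-\|\nabla U\|_2^2-\int U\cdot\big((U\cdot\nabla)v+F_*-H_\eps\nabla\varphi_\eps+c_0\chi\nabla(\nabla\cdot\xi)\big),\\
\frac d{dt}\int\mu_\eps&=-\int\frac{H_\eps^2}\eps-\int H_\eps v_\eps\cdot\nabla\varphi_\eps,\\
-\frac d{dt}\int\xi\cdot\nabla\psi_\eps&=-\int\partial_t\xi\cdot\nabla\psi_\eps-\int(\nabla\cdot\xi)\Big(\frac{g_\eps H_\eps}\eps+v_\eps\cdot\nabla\psi_\eps\Big).
\end{align*}
Define
\[
N_\eps:=H_\eps-\eps(B-v)\cdot\nabla\varphi_\eps,\qquad
M_\eps:=g_\eps\big(\nabla\cdot\xi+(B-v)\cdot\xi\big)+(B-v)\cdot f_\eps,
\]
so that $N_\eps+M_\eps=H_\eps+g_\eps\nabla\cdot\xi$. We add the three identities, write $v_\eps=U+B-(B-v)$, and integrate by parts in the terms $(\nabla\cdot\xi)U\cdot\nabla\psi_\eps$ and $H_\eps B\cdot\nabla\varphi_\eps$. The result is
\begin{equation}\label{eq:Eevolution}
\begin{aligned}
\frac d{dt}E_r={}&-\|\nabla U\|_2^2-\int U\cdot\big((U\cdot\nabla)v+F_*\big)+\int\Phi\,U\cdot\nabla(\nabla\cdot\xi)\\
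&-\frac1\eps\int N_\eps(N_\eps+M_\eps)+\mathrm{Res},
\end{aligned}
\end{equation}
where
\[
\mathrm{Res}:=\int\mathbf T_\eps:\nabla B-\int\big((\nabla\cdot\xi)B+\partial_t\xi\big)\cdot\nabla\psi_\eps.
\]
By the definition of $f_\eps$,
\[
\mathbf T_\eps=(e_r+\xi\cdot\nabla\psi_\eps)\mathrm{Id}-\frac{f_\eps\otimes f_\eps}\eps-\xi\otimes\nabla\psi_\eps-\nabla\psi_\eps\otimes\xi+\frac{g_\eps^2}\eps\xi\otimes\xi.
\]
Inserting this and using \eqref{eq:transport}, we find
\[
\mathrm{Res}=\int\Big(e_r\mathrm{Id}-\frac{f_\eps\otimes f_\eps}\eps\Big):\nabla B+\int\nabla\psi_\eps\cdot\big(\nabla\cdot(\xi\otimes B-B\otimes\xi)\big).
\]
The last integral vanishes, since the divergence of a compactly supported skew-symmetric field is solenoidal. By \eqref{eq:density} and \eqref{eq:bounds}, we have $|\mathrm{Res}|\le Cr^{-2}E_r$ and $M_\eps^2/\eps\le Cr^{-2}e_r$. As $r\le1$, we conclude that
\begin{equation}\label{eq:Ebound}
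\frac d{dt}E_r\le-\|\nabla U\|_2^2-\int\frac{N_\eps^2}{2\eps}+\frac C{r^2}E_r+\frac C{r^2}\int_{\{|d_\II|<r\}}|\Phi||U|+\|F_*\|_2^2.
\end{equation}
If $\II$ is empty, then $\xi=0$, $B=v$ and $M_\eps=0$, and \eqref{eq:Eevolution} gives the last assertion of the proposition.

\textit{Step 3: Evolution of $\Evol$.}
The functions $\vartheta$ and $\chi\vartheta=\min\{\vartheta,0\}$ are Lipschitz and transported by $B$. Furthermore,
\[
\partial_t\psi_\eps+B\cdot\nabla\psi_\eps=-\frac{g_\eps N_\eps}\eps-U\cdot\nabla\psi_\eps,\qquad\int\chi\,U\cdot\nabla\vartheta=0.
\]
Therefore
\[
r\frac d{dt}\Evol=\int\Phi\vartheta\,\nabla\cdot B-\int\frac{\vartheta g_\eps N_\eps}\eps+\int\Phi\,U\cdot\nabla\vartheta.
\]
By \eqref{eq:density}, \eqref{eq:bounds} and Young's inequality,
\[
\frac d{dt}\Evol\le\int\frac{N_\eps^2}{2\eps}+\frac C{r^2}\EE_r+\frac C{r^2}\int_{\{|d_\II|<r\}}|\Phi||U|.
\]
We add this to \eqref{eq:Ebound}. By \eqref{eq:coercivity1} and $r\le1$, the terms containing $|\Phi||U|$ are bounded by $\|\nabla U\|_2^2+Cr^{-2}\EE_r$. This finishes the proof.
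\end{proof}

\section{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
We proceed in three steps.

\textit{Step 1: Uniqueness on compact intervals.}
Consider two strong solutions on a compact interval with the same data, and a scale which is admissible for both. Solve \eqref{eq:NSAC} with well-prepared data. By Proposition~\ref{prop:relEnergy} and \eqref{eq:coercivity2}, $(\psi_\eps,v_\eps)$ converges to the pair $(c_0\chi,v)$ of each of the two solutions. So they coincide.

\textit{Step 2: Continuation.}
By Proposition~\ref{prop:local} and Step~1, there is a unique maximal strong solution on some interval $[0,T_*)$. If $N\ge1$, then $T_*\le\min_iT_i$ by \eqref{eq:area}.

Whenever $T_*$ is finite, Proposition~\ref{prop:extinction} shows that $v(T_*)$ and the surviving curves are valid data for Proposition~\ref{prop:local}. We restart the flow from them. The concatenated velocity lies in $\mathbb E$. The surviving curves, in the normalized parametrization, are of class \eqref{eq:classX} across $T_*$, because $X_t\in C^1$ depends continuously on $(X,v)\in C^3\times C^1$. If no curve were vanishing, this would contradict maximality. Hence $T_*=\min_iT_i$ if $N\ge1$, and $T_*=\infty$ if $N=0$.

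Each restart lowers the number of curves, so we obtain a global strong solution after at most $N$ restarts. In any global strong solution, the extinction times are fixed by \eqref{eq:area}. Uniqueness thus follows from Step~1, applied between consecutive extinction times. Properties i)--iii) and the H\"older continuity in iv) follow from \eqref{eq:area}, Lemma~\ref{lem:avoidance}, Proposition~\ref{prop:extinction} and \eqref{eq:embedding}.

\textit{Step 3: Large times.}
After the last extinction time $T$, we have $F=0$. Then \eqref{eq:energy} and \eqref{eq:H1} show that $\|\nabla v\|_2$ and $\|Av\|_2$ lie in $L^2(T,\infty)$. Hence $\|(v\cdot\nabla)v\|_4\le C\|\nabla v\|_2\|Av\|_2$ is integrable on $(T,\infty)$. By \eqref{eq:duhamel} and \eqref{eq:semigroupIntegrated}, so is $\|\nabla v\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
We take $r_0$ admissible at time zero. The estimate for $T<\min_iT_i$ follows at once from Proposition~\ref{prop:relEnergy} and Lemma~\ref{lem:coercivity}.

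Let $S_1<\dots<S_K$ be the extinction times, and put $S_0:=0$. Let $\II^k(t)$ be the union of the curves with $T_i>S_k$. We write $\EE_r^k$ for the functional built from $v$, the interface $\II^k$, and its phase indicator. We shall find $\gamma=\gamma(c_0)$ such that the following holds for $k<K$ and for $\delta_k>0$ in any bounded set:
\begin{equation}\label{eq:induction}
\EE^k_{r_k}(S_k)\le\delta_k\quad\Longrightarrow\quad
\sup_{[S_k,S_{k+1}]}\Err_\eps^2+\EE^{k+1}_{r_{k+1}}(S_{k+1})\le C\delta_k^\gamma.
\end{equation}
Here the admissible scales $r_k$ and the constant $C$ do not depend on $\eps$, on $\delta_k$, or on the weak solution. Fix $k$ and write $T=S_{k+1}$.

\textit{Step 1: Approaching the singular time.}
Let $h_j:=4^{-j}h_0$ and $\rho_j:=\frac14\sqrt{h_j}$. By Theorem~\ref{thm:regularity}, the curves vanishing at $T$ are, for $t$ near $T$, $C^3$-close after rescaling to circles of radius $\sqrt{2(T-t)}$. All curves stay a fixed distance apart and away from $\partial\Omega$, and $\nabla v$ is bounded. We can therefore choose $h_0<T-S_k$ so small that, for every $j\ge0$, the scale $\rho_j$ is admissible for $\II^k$ on $[S_k,T-h_j]$. We may also assume that $r_{k+1}:=\rho_0$ is admissible for $\II^{k+1}$ on $[S_k,T]$.

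By \eqref{eq:scales} and Proposition~\ref{prop:relEnergy}, $\EE^k_{\rho_0}\le C\delta_k$ on $[S_k,T-h_0]$. For $j\ge1$, the interval $J_j:=[T-h_{j-1},T-h_j]$ has length $48\rho_j^2$. The same two results thus give
\[
\sup_{J_j}\EE^k_{\rho_j}\le2^M\EE^k_{\rho_{j-1}}(T-h_{j-1}),
\]
where $M\ge1$ depends only on $c_0$. Consequently $\sup_{J_j}\EE^k_{\rho_j}\le C2^{Mj}\delta_k$.

Set $\gamma:=1/(M+1)$, and let $j\ge0$ be the least integer with $2^{-j}\le\delta_k^\gamma$. Then $2^{Mj}\delta_k\le C\delta_k^\gamma$. With $h:=h_j$ and $\rho:=\rho_j$, and using \eqref{eq:coercivity2}, we obtain
\begin{equation}\label{eq:beforeCrossing}
\sqrt h+\EE^k_\rho(T-h)+\sup_{[S_k,T-h]}\Err_\eps^2\le C\delta_k^\gamma.
\end{equation}

\textit{Step 2: Discarding the vanishing curves.}
At time $T-h$, the triples $(\chi,\xi_\rho,\vartheta_\rho)$ of $\II^k$ and $\II^{k+1}$ differ only within distance $\rho$ of the regions enclosed by the vanishing curves. This set has area at most $Ch$. We use
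\[
-\int_\Omega\xi_\rho\cdot\nabla\psi_\eps\,dx=\int_\Omega\psi_\eps\nabla\cdot\xi_\rho\,dx,
\]
together with $0\le\psi_\eps\le c_0$ and $|\nabla\cdot\xi_\rho|\le C/\rho$. It follows that $|\EE^{k+1}_\rho-\EE^k_\rho|\le Ch/\rho\le C\sqrt h$ at this time. By \eqref{eq:scales} and \eqref{eq:beforeCrossing},
\[
\EE^{k+1}_{r_{k+1}}(T-h)\le2\EE^{k+1}_\rho(T-h)\le C\delta_k^\gamma.
\]

\textit{Step 3: Reaching the singular time.}
On $[T-h,T]$, the pair $(\II^{k+1},v)$ satisfies \eqref{eq:forced} with $F_*=F[\II^k\setminus\II^{k+1}]$. By Lemmas~\ref{lem:force} and~\ref{lem:density} and Proposition~\ref{prop:extinction},
\[
\int_{T-h}^T\|F_*\|_2^2\,dt\le C\int_{T-h}^Tz\,dt\le Ch^{3/4}.
\]
Proposition~\ref{prop:relEnergy}, now at the fixed scale $r_{k+1}$, gives $\EE^{k+1}_{r_{k+1}}\le C\delta_k^\gamma$ on $[T-h,T]$. On this interval, the discarded curves have length at most $C\sqrt h$ and enclose area at most $Ch$. Hence \eqref{eq:coercivity2} gives $\Err_\eps^2\le C\delta_k^\gamma$ there as well. This proves \eqref{eq:induction}.

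\textit{Step 4: Conclusion.}
Iterating \eqref{eq:induction} proves \eqref{eq:mainEstimate} on $[0,S_K]$, and gives $\EE^K_{r_K}(S_K)\le C\delta^{\gamma^K}$. For $t\ge S_K$ the interface is empty. The last assertion of Proposition~\ref{prop:relEnergy} and Theorem~\ref{thm:regularity}~iv) then give
\[
\sup_{t\ge S_K}\int_\Omega\frac12|v_\eps-v|^2+\mu_\eps\,dx\le C\delta^{\gamma^K}.
\]
Since $\psi_\eps=0$ on $\partial\Omega$, we also have $\|\psi_\eps\|_1\le C\|\nabla\psi_\eps\|_1\le C\int_\Omega\mu_\eps\,dx$. This proves \eqref{eq:mainEstimate} for all times.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convergence}]
By \eqref{eq:functionals} and \eqref{eq:energyDifference}, $\Err_\eps(0)\to0$ implies $\EE_{r_0}(0)\to0$. The uniform convergence and the rate thus follow from Theorem~\ref{thm:convergence}. Fix $t\ge0$. Since $\mu_\eps\ge|\nabla\psi_\eps|$ and $\psi_\eps\to c_0\chi$ in $L^1$, every weak-$*$ limit of $\mu_\eps\,dx$ on $\overline\Omega$ dominates $c_0\HH\llcorner\II(t)$. It has the same total mass, so the two measures are equal.
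\end{proof}

\appendix
\section{Short-time existence for the sharp interface limit model}

Short-time existence for \eqref{eq:limit} is known in several settings~\cite{Maekawa,AbelsMoser,HenselLiu}. We record a proof in the class in which the flow is restarted.

\begin{proposition}\label{prop:local}
Let $v_0$ be an admissible velocity, and let $\II(0)$ be a finite union of disjoint $C^{3,\alpha}$ Jordan curves in $\Omega$. Then a strong solution with these data exists on some interval $[0,T]$ with $T>0$.
\end{proposition}

\begin{proof}
For $T\le1$, let $\mathcal B$ be the closed unit ball around $e^{-tA}v_0$ in the space $C^{1+\alpha,(1+\alpha)/2}(\overline\Omega\times[0,T];\R^2)$. It is a compact convex subset of $C([0,T];C^1(\overline\Omega))$. For $\tilde v\in\mathcal B$ and each curve, consider the quasilinear parabolic system
\[
X_t=\frac{X_{uu}}{|X_u|^2}+\tilde v(X,t)\qquad\text{on }\Sone\times[0,T],
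\]
starting from the given curve. Its normal component is \eqref{eq:limit2} with drift $\tilde v$. The standard contraction argument in $C^{2+\alpha,1+\alpha/2}$ yields a unique solution if $T$ is small, uniformly in $\tilde v\in\mathcal B$. Differentiating in $u$ and applying the Schauder estimates bounds it in $C^{3+\alpha,(3+\alpha)/2}$, again uniformly. For small $T$, the curves stay $C^1$-close to the initial ones. They are then embedded, disjoint and contained in $\Omega$, and their length ratios are uniformly bounded.

Let $\widetilde\II$ be their union. Define $\mathcal S\tilde v:=v$ as the solution of
\[
\partial_tv+Av=F[\widetilde\II]-\mathbb P(\tilde v\cdot\nabla)\tilde v,\qquad v(0)=v_0.
\]
By Lemma~\ref{lem:force}, the right hand side is bounded in $L^\infty(0,T;L^4_\sigma)$, uniformly in $\tilde v$ and $T$. We extend it by zero to $(0,1)$. Maximal regularity and \eqref{eq:embedding} then give
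\[
\|v-e^{-tA}v_0\|_{C^{1+\alpha,(1+\alpha)/2}}\le CT^{1/8}.
\]
So $\mathcal S$ maps $\mathcal B$ into itself for small $T$.

If $\tilde v_n\to\tilde v$ in $C([0,T];C^1(\overline\Omega))$ within $\mathcal B$, the curves converge in $C([0,T];C^3)$ by compactness and uniqueness. The right hand sides then converge weakly in $L^8(0,T;L^4_\sigma)$, and $\mathcal S\tilde v_n\to\mathcal S\tilde v$ by compactness of $\mathcal B$. Schauder's theorem provides a fixed point of $\mathcal S$, which is a strong solution.
\end{proof}

\end{document}
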